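\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\p}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\supp}{\operatorname{supp}}

\title[Wiener's criterion for large solutions]{Wiener's criterion for large solutions of semilinear heat and Kolmogorov equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
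We characterize, by a series of capacities, the boundary points of an arbitrary open set of space-time at which a solution of $\cL u+u^q=0$ can blow up. Here $q>1$ is arbitrary, and $\cL$ is the heat operator or any dilation invariant Kolmogorov operator. The same series bounds the maximal solution from above and from below. The proof depends on two barriers built from powers of the fundamental solution. In the degenerate case they break down where the diffusion gradient of the kernel vanishes, and we repair them by sharpening a bounded correction recently introduced by Garofalo.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main theorem}

When $q>1$, the equation $\Delta u=u^q$ has in every smooth bounded domain a solution which tends to infinity at the boundary \cite{Ke,Os}. In a rough domain such a \emph{large solution} need not exist, and one asks for a geometric test like Wiener's. It was found by Dhersin and Le Gall \cite{DL97} for $q=2$, and by Labutin \cite{La} for every $q>1$. Marcus and V\'eron \cite{MV09} then estimated the maximal solution from both sides by a capacitary series.

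Less is known for the evolution equation $\p_tu-\Delta u+u^q=0$. For $q=2$, Delmas and Dhersin \cite{DD} used the Brownian snake to characterize the points of blow-up by a weighted capacity of the whole complement. For general $q$, Marcus and V\'eron \cite{MV13} studied solutions whose singular set lies in a hyperplane $\{t=0\}$. In noncylindrical domains Nguyen and V\'eron \cite{NV} obtained one sufficient and one necessary condition of Wiener type. These do not match: the first sees only the part of the complement inside a paraboloid, and the second disregards the Gaussian decay of the heat kernel. To our knowledge, no necessary and sufficient condition has been available for any $q\neq2$.

In the linear theory the corresponding gap was closed by Evans and Gariepy \cite{EG}, by means of a barrier which is a function of the heat kernel. Garofalo \cite{G} has recently extended their criterion to Kolmogorov operators, by adding a bounded correction to the logarithm of the kernel. For other recent parabolic Wiener tests, which concern continuous boundary data, see \cite{AP,JKL}.

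In this paper we develop the idea of \cite{G} to solve the blow-up problem for
\begin{equation}\label{eq}
\cL u+u^q=0,\qquad q>1,
\end{equation}
where
\[
\cL=Y-\Delta_0,\qquad Y=\p_t-\langle Bx,\nabla_x\rangle .
\]
Here $x=(x_0,\dots,x_k)\in\R^n=\R^{n_0}\times\dots\times\R^{n_k}$, and $\nabla_0,\Delta_0$ act on the variable $x_0$. The matrix $B$ is given by $(Bx)_0=0$ and $(Bx)_j=B_jx_{j-1}$, where $B_j$ has rank $n_j$. The case $k=0$ is the heat operator, and the simplest case with $k=1$ is Kolmogorov's operator $\p_t-\p_{xx}-x\p_y$. We do not treat the inhomogeneous drifts which are also allowed in \cite{G}. Throughout,
\[
\gamma=\frac1{q-1},\qquad q'=\frac q{q-1}=1+\gamma .
\]

We recall the geometry of these operators, see \cite{LP}. Let $E$ be the diagonal matrix which multiplies $x_j$ by $2j+1$, and put $D_\la=\la^E$ and $N=\operatorname{tr}E$. The operator $\cL$ and its adjoint $\cL^*=-Y-\Delta_0$ are hypoelliptic. They are left invariant and homogeneous of degree two for the group law and dilations
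\[
(x,t)\circ(y,\tau)=(y+e^{-\tau B}x,t+\tau),\qquad \delta_\la(x,t)=(D_\la x,\la^2t).
\]
We fix a left invariant distance $d$ which is homogeneous of degree one \cite{HS} and satisfies $|t-\tau|\le d((x,t),(y,\tau))^2$. Its open balls are denoted by $Q(z,r)$, and $aQ(z,r)=Q(z,ar)$. For the heat operator one can take the usual parabolic cylinders.

Let $\Pi$ be the orthogonal projection of $\R^n$ onto the layer $x_0$. The matrix $S(s)=\int_0^se^{\sigma B}\Pi e^{\sigma B^T}d\sigma$ is positive definite for $s>0$. The fundamental solution of $\cL$ is $\Gamma(z;\zeta)=h(z^{-1}\circ\zeta)$, where $h=0$ for $t\geq0$ and, with $s=-t>0$,
\begin{equation}\label{h}
h(x,-s)=c_*s^{-N/2}e^{-m(x,-s)},\qquad m(x,-s)=\tfrac14\langle S(s)^{-1}x,x\rangle .
\end{equation}
The constant $c_*$ makes $\int h(x,-s)\,dx=1$. We write
\[
\Gamma\mu(z)=\int\Gamma(z;\zeta)\,d\mu(\zeta),\qquad \Gamma^*f(\zeta)=\int\Gamma(z;\zeta)f(z)\,dz .
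\]

A \emph{solution} of \eqref{eq} is a nonnegative continuous function which satisfies the equation in the sense of distributions. Let $\Omega\subset\R^{n+1}$ be open, and let $F=\R^{n+1}\setminus\Omega$. Among the solutions in $\Omega$ there is a largest one, which we denote by $U_F$; see Lemma \ref{L:max}.

\begin{definition}
A point $z_*\in\p\Omega$ is \emph{$q$-regular} if some solution of \eqref{eq} in $\Omega$ tends to infinity as $\Omega\ni z\to z_*$. Equivalently, $U_F$ does so.
\end{definition}

\subsection{The Wiener-type criterion}

For a compact subset $K$ of an open set $O$, let
\begin{gather*}
\capa(K,O)=\inf\{\cE(\varphi):\ \varphi\in C_c^\infty(O),\ \varphi\geq0,\ \varphi\geq1\text{ on }K\},\\
\cE(\varphi)=\int\bigl(|\nabla_0^2\varphi|^{q'}+|Y\varphi|^{q'}\bigr)\,dz .
\end{gather*}
For the heat operator this is the $W^{2,1}_{q'}$ capacity of Baras and Pierre \cite{BP}, taken relative to $O$.

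The complement has to be examined at the scale on which the kernel is essentially constant. With $\xi=\nabla_xm$, this scale is
\begin{equation}\label{rho}
\varrho(x,-s)=\Bigl(s^{-1/2}+\sum_{j=0}^k|\xi_j|^{1/(2j+1)}\Bigr)^{-1}.
\end{equation}
For the heat operator $\varrho\asymp s/(\sqrt s+|x|)$, which at $s=1$ is the radius of the admissible balls of Gaussian harmonic analysis \cite{MM}. Let $\theta$ be the constant in Lemma \ref{L:whitney}. A \emph{Whitney family} is a covering of $\{t<0\}$ by balls $Q_i=Q(z_i,r_i)$, with $r_i=\theta\varrho(z_i)$, such that the balls $\frac15Q_i$ are pairwise disjoint. We fix any such family, put $h_i=h(z_i)$, and define the \emph{Wiener series}
\begin{equation}\label{W}
\cW_F(z)=\sum_ih_i\,\capa\bigl(F\cap(z\circ\overline{Q_i}),\ z\circ2Q_i\bigr).
\end{equation}

\begin{theorem}[Wiener's criterion]\label{T:wiener}
Let $q>1$, let $\Omega\subset\R^{n+1}$ be open, and let $z_*\in\p\Omega$. Then
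\[
z_*\text{ is $q$-regular}\quad\Longleftrightarrow\quad\cW_F(z_*)=\infty .
\]
If $\cW_F(z_*)<\infty$, then $U_F$ is bounded along a sequence of points of $\Omega$ which tends to $z_*$ from earlier times.
\end{theorem}

Consequently, there is a solution which blows up on a prescribed part of $\p\Omega$, for instance the parabolic boundary, if and only if the series diverges at every point of that part. The criterion goes together with a pointwise estimate. Let $\cM(F)$ be the set of finite measures $\mu\geq0$ with compact support in $F$ such that $\Gamma\mu\in L^q_{\rm loc}(\R^{n+1})$. For such a measure let $u_\mu$ be the solution of $\cL u+u^q=\mu$ constructed in Section \ref{S:max}.

\begin{theorem}[The maximal solution]\label{T:two}
There is a constant $C$, depending only on $q$, $B$ and $d$, such that for every closed set $F\subset\R^{n+1}$ and every $z\notin F$,
\begin{equation}\label{two}
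C^{-1}\cW_F(z)\le U_F(z)\le C\,\cW_F(z).
\end{equation}
Moreover, $U_F=\sup\{u_\mu:\mu\in\cM(F)\}$ outside $F$.
\end{theorem}

The last assertion says that $U_F$ is $\sigma$-moderate. For the heat operator, $1<q\le2$ and $F$ compact, Dynkin \cite{Dy} showed that $1-e^{-U_F(z)}$ is the probability that $F$ is hit by the graph of super-Brownian motion with branching mechanism $u^q$, run backward in time from a unit mass at $z$. By \eqref{two} this probability is comparable to $\min\{1,\cW_F(z)\}$. When $F=F_0\times\R$, the function $U_F$ does not depend on $t$, so both theorems also cover the stationary equation $\Delta_0u+\langle Bx,\nabla u\rangle=u^q$.

The series can be evaluated on domains of Petrovski\u{\i} type. For the heat operator and $q=2$, the following test is due to Dhersin and Le Gall \cite{DL98}.

\begin{corollary}\label{C:pet}
Let $L:(0,1]\to[1,\infty)$ be continuous and nonincreasing. The origin is $q$-regular for $\Omega=\{(x,-s):0<s<1,\ m(x,-s)<L(s)\}$ if and only if
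\[
\int_0^1L(s)^{\frac n2+\gamma}e^{-L(s)}\frac{ds}{s^{1+\gamma}}=\infty .
\]
\end{corollary}

This example also shows that the Whitney balls cannot be replaced by the entire kernel annuli of the linear theory; see Remark \ref{R:rings}.

\subsection{Two weighted inequalities for the kernel}

The next result plays the part which the strong Harnack inequality plays in \cite{EG,G}. It limits the influence of distant level sets of the kernel on one another.

\begin{theorem}\label{T:barrier}
There are $\kappa>0$ and $C$, depending only on $q$ and $B$, such that the functions
\[
\omega=s^{1/2}e^{\kappa m},\qquad \Phi=(\varrho^{-2}\omega)^\gamma,\qquad \Psi=h\omega
\]
satisfy
\begin{equation}\label{schur}
\Gamma(\varrho^{-2}\Phi)\le C\Phi,\qquad \Gamma^*(\varrho^{-2}\Psi)\le C\Psi\qquad\text{in }\{t<0\}.
\end{equation}
Both integrals are taken over $\{t<0\}$.
\end{theorem}

\subsection{Description of the results}

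The upper bound in \eqref{two} follows from subadditivity and from the test function method of \cite{BP}, applied in one Whitney ball at a time. For the lower bound we put a capacitary measure on each piece $F\cap\overline{Q_i}$, as in the elliptic works \cite{La,MV09}. If $\mu$ is the sum of these measures, then
\[
u_{\la\mu}(0)\geq\la\,\Gamma\mu(0)-\la^q\int h\,(\Gamma\mu)^q .
\]
The first term is comparable to $\la$ times the Wiener series. The difficulty is to bound the last integral by the \emph{first} power of that series. We do so by a Schur test whose two halves are the inequalities \eqref{schur}.

To prove \eqref{schur} we look for supersolutions of $\cL$ and $\cL^*$ which are comparable to $\Phi$ and $\Psi$ and are strict at the rate $\varrho^{-2}$. For the heat operator, powers of the kernel supply this rate. For degenerate operators they supply nothing on the set $\nabla_0h=0$, which is the obstruction found in \cite{G}. The remedy there is to add to $\log h$ the logarithm of a quotient of two quadratic forms, one of which solves a Lyapunov equation. This bounded term produces the rate $1/s$. It suffices for the linear criterion, but $s\varrho^{-2}$ is unbounded on the bad set. We keep Garofalo's correction and add a second one of the same kind: the logarithm of a quotient of two implicit Lyapunov functions, which are homogeneous under the \emph{anisotropic} dilations. It yields exactly the rate $\varrho^{-2}$, and with the opposite sign it serves for $\cL^*$.

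Implicit Lyapunov functions of this type go back to Korobov \cite{Ko} in control theory. Bounded weights with a subelliptic gain are also familiar in microlocal analysis \cite{HSS,PS}.

\subsection{Organization}

Section \ref{S:pre} contains the facts we need on Whitney families, maximal solutions and capacity. Section \ref{S:model} displays the obstruction and the new correction for Kolmogorov's operator. Theorem \ref{T:barrier} is proved in Section \ref{S:bar}, and the capacitary estimates in Section \ref{S:pot}. The proofs of the main results are completed in Section \ref{S:proof}.

\section{Preliminaries}\label{S:pre}

The letters $c,C$ denote positive constants depending only on $q$, $B$ and $d$, and $\asymp$ denotes comparability with such constants. Since $h$ is smooth away from the origin and homogeneous of degree $-N$,
\begin{equation}\label{size}
\Gamma(z;\zeta)\le Cd(z,\zeta)^{-N},\qquad|\nabla_{0,\zeta}\Gamma(z;\zeta)|\le Cd(z,\zeta)^{-N-1}.
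\end{equation}
Both kernels are locally integrable, because $|Q(z,r)|=cr^{N+2}$.

\subsection{The scale of the kernel}

The matrix $S(s)$ satisfies
\begin{equation}\label{S}
S'(s)=\Pi+BS(s)+S(s)B^T,\qquad S(s)=D_{\sqrt s}\,S\,D_{\sqrt s},\qquad S:=S(1).
\end{equation}
Since $\xi=\frac12S(s)^{-1}x$, the first identity gives
\begin{equation}\label{Ym}
Ym=|\xi_0|^2,\qquad Y\xi=\bigl(B^T+S(s)^{-1}\Pi\bigr)\xi .
\end{equation}

\begin{lemma}\label{L:whitney}
There is $\theta\in(0,1)$ such that, for every $z\in\{t<0\}$, the ball $Q(z,4\theta\varrho(z))$ lies in $\{t<0\}$. On this ball $s$ and $\varrho$ vary by at most a factor $2$, and $m$ oscillates by at most $1$. Whitney families exist, and for each of them the balls $4Q_i$ have overlap at most $C$.
\end{lemma}

\begin{proof}
By dilation we may assume that $\varrho(z)=1$, so that $s\geq1$ and $|\xi|\le C$ at $z$. By \eqref{S}, the matrices $S(s)^{-1}$ are bounded for $s\geq1/2$. The point $z\circ(y,\tau)$ is reached from $z$ by following $Y$ for the time $\tau$ and then adding $y$ to the space variable. By \eqref{Ym} and $\nabla_x\xi=\frac12S(s)^{-1}$, the quantities $s,\xi,m$ change by at most $C(|\tau|+|y|)$ when $|\tau|,|y|\le1/2$. Since $\varrho^{-1}$ is a uniformly continuous function of $(s,\xi)$ on $s\geq1/2$, the assertions about the ball hold for small $\theta$.

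Take a maximal family of points $z_i$ for which the balls $\frac15Q_i$ are disjoint. For any $z\in\{t<0\}$ the ball $Q(z,\theta\varrho(z)/5)$ meets some $\frac15Q_i$. Then $\varrho(z)\le4\varrho(z_i)$, and hence $z\in Q_i$. Finally, the balls $4Q_i$ through a given point have comparable radii, so a comparison of volumes bounds their number.
\end{proof}

In particular, each of $h,\varrho,\omega,\Phi,\Psi$ is comparable on $4Q_i$ to its value at $z_i$, and $|\xi_0|\le C/r_i$ there. Given a closed set $F$, we shall write
\[
K_i=F\cap\overline{Q_i},\qquad c_i=\capa(K_i,2Q_i),\qquad\text{so that}\quad\cW_F(0)=\sum_ih_ic_i .
\]

\subsection{Maximal solutions}\label{S:max}

Averaging left translates of a function against a smooth approximate identity commutes with $\cL$. We refer to this operation as mollification. It extends the weak maximum principle to continuous functions: if $O$ is bounded, $\cL w\le0$ in the sense of distributions on $\{w>0\}\subset O$, and $\limsup w\le0$ on $\p O$, then $w\le0$.

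\begin{lemma}\label{L:comp}
Let $O$ be open, and let $u,v\geq0$ be continuous in $O$. If $\cL u+u^q\le\cL v+v^q$ and $\limsup(u-v)\le0$ at each finite point of $\p O$, then $u\le v$. Every solution in a ball $Q(z,R)$ satisfies
\begin{equation}\label{KO}
u(z)\le CR^{-2\gamma}.
\end{equation}
The solutions in $O$ form a compact family for locally uniform convergence.
\end{lemma}

\begin{proof}
Take $0\le\psi\in C_c^\infty(Q(0,1))$ with $\psi(0)=1$. Since $2\gamma+2=2\gamma q$, for large $C$ the function $b_R=CR^{-2\gamma}(\psi\circ\delta_{1/R})^{-2\gamma}$ satisfies $\cL b_R+b_R^q\geq0$ where it is finite. As $(v+b_R)^q\geq v^q+b_R^q$, the maximum principle gives $u\le v+b_R$, and we let $R\to\infty$. The same barrier, translated to $z$, gives \eqref{KO}. On a ball $Q\Subset O$, a solution is the sum of $-\Gamma(u^q1_Q)$ and a bounded solution of $\cL w=0$. Thus \eqref{KO}, \eqref{size} and hypoellipticity give equicontinuity.
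\end{proof}

For $\mu\in\cM(\R^{n+1})$ there is a unique function $u_\mu$ such that
\begin{equation}\label{umu}
u_\mu=\Gamma\mu-\Gamma(u_\mu^q),\qquad0\le u_\mu\le\Gamma\mu .
\end{equation}
We recall the standard argument, cf.\ \cite{BP}. If $\mu=f\in C_c^\infty$, monotone iteration between $0$ and $\Gamma f$ gives a bounded continuous $u_f$. In general, mollify $\mu$ to obtain functions $f_j\geq0$. Then $\Gamma f_j\to\Gamma\mu$ in $L^q$ on every half-space $\{t<T\}$. Since $\Gamma$ is compact from $L^1$ to $L^1_{\rm loc}$, a subsequence of $u_{f_j}$ converges almost everywhere. By domination it converges in $L^q(\{t<T\})$, and the limit satisfies \eqref{umu}. If $\mu\le\mu'$, Kato's inequality gives $\cL(u_\mu-u_{\mu'})_+\le0$, and integration in $x$ gives $u_\mu\le u_{\mu'}$. This proves uniqueness and monotonicity. Outside $\supp\mu$ the function $u_\mu$ is a solution of \eqref{eq}, and \eqref{umu} holds there at every point.

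For a closed set $F$, let $F_\delta=\{z:d(z,F)<\delta\}$ and
\[
U^\delta=\sup\{u_f:\ 0\le f\in C_c^\infty(F_\delta)\}.
\]

\begin{lemma}\label{L:max}
As $\delta\downarrow0$, the functions $U^\delta$ decrease on $\R^{n+1}\setminus F$ to the largest solution $U_F$ in that set. The map $F\mapsto U_F$ is monotone and finitely subadditive. Moreover,
\begin{equation}\label{subadd}
U_F(z)\le\sum_iU_{K_i}(z)\qquad\text{if }z=(x,t)\notin F,\ t\le0 .
\end{equation}
\end{lemma}

\begin{proof}
There is an increasing sequence of admissible functions $f$ which eventually dominates each admissible function. Hence $U^\delta$ is an increasing limit of functions $u_f$. By Lemma \ref{L:comp} it is a solution outside $\overline{F_\delta}$, and $U_F=\lim U^\delta$ is a solution outside $F$.

The functions $u_f$ can be made arbitrarily large on any compact subset of $F_\delta$. Indeed, if $0\le\varphi\in C_c^\infty(F_\delta)$ and $f\geq\cL\varphi+\varphi^q$, then $u_f\geq\varphi$. Given a solution $u$ outside $F$, choose $f$ so that $u_f\geq u$ on $\{d(\cdot,F)=\delta/2\}\cap\overline{Q(0,R)}$. Then $u\le u_f+b_R\le U^\delta+b_R$ where $d(\cdot,F)>\delta/2$. Letting $R\to\infty$ and $\delta\to0$, we find $u\le U_F$.

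Monotonicity is clear. Subadditivity follows from a partition of unity and the inequality $u_{f+g}\le u_f+u_g$.

To prove \eqref{subadd}, cover $F$ by the two sets $F\setminus Q(z,R)$ and $F\cap\{t\geq-\tau\}$, together with finitely many $K_i$. By \eqref{KO}, the first set contributes at most $CR^{-2\gamma}$ at $z$. The maximal solutions of the second set vanish at times earlier than $-\tau$, and they are equicontinuous near $z$. Hence their values at $z$ tend to zero with $\tau$. Let $R\to\infty$ and $\tau\to0$.
\end{proof}

\subsection{Capacity}

Let $Q$ be a ball of radius $r$, and let $0\le\varphi\in C_c^\infty(2Q)$. Then
\begin{equation}\label{poin}
\int\Bigl(r^{-2}\varphi+r^{-1}|\nabla_0\varphi|+\frac{|\nabla_0\varphi|^2}{\varphi}\Bigr)^{q'}\le C\cE(\varphi),
\end{equation}
where the quotient is taken to be zero on $\{\varphi=0\}$. The first two terms are controlled by Poincar\'e's inequality in $x_0$, since this variable oscillates by at most $Cr$ on $2Q$. The bound for the third is Maz'ya's inequality \cite{Ma}. In one variable it follows from
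\[
\int\frac{|\varphi'|^{2q'}}{(\varphi+\e)^{q'}}=\frac{2q'-1}{q'-1}\int\frac{|\varphi'|^{2q'-2}\varphi''}{(\varphi+\e)^{q'-1}}
\]
by H\"older's inequality, on letting $\e\to0$. From \eqref{poin} and scaling we obtain, for compact $K\subset\overline Q$,
\begin{equation}\label{capsize}
c\,r^{-2q'}|K|\le\capa(K,2Q)\le C\,r^{-2q'}|Q| .
\end{equation}

We shall also use the Calder\'on--Zygmund estimate
\begin{equation}\label{CZ}
\cE(\varphi)\le C\int|\cL^*\varphi|^{q'},\qquad\varphi\in C_c^\infty(\R^{n+1}).
\end{equation}
See \cite{Fo,BCM}, and note that time reversal turns $\cL^*$ into the operator of our class with drift $-B$.

\begin{lemma}[Capacitary measures]\label{L:meas}
For every ball $Q$ and every compact $K\subset\overline Q$ there is $\mu\in\cM(K)$ such that
\[
\mu(K)=\capa(K,2Q),\qquad\int_{4Q}(\Gamma\mu)^q\le C\capa(K,2Q).
\]
\end{lemma}

\begin{proof}
By invariance we may assume that $Q=Q(0,1)$. We may also assume that $\alpha=\capa(K,2Q)>0$. Fix $0\le\psi\in C_c^\infty(2Q)$ with $\psi=1$ on $\overline Q$. Let $0\le f\in C_c^\infty(4Q)$ satisfy $\|f\|_{q'}\le1$. Then
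\[
\cL^*(\psi\Gamma^*f)=\psi f+(\cL^*\psi)\Gamma^*f-2\nabla_0\psi\cdot\nabla_0\Gamma^*f,
\]
so \eqref{size} and \eqref{CZ} give $\cE(\psi\Gamma^*f)\le C$. By the definition of capacity, $\min_K\Gamma^*f\le C\alpha^{-1/q'}$.

The pairing $\int\Gamma^*f\,d\nu=\int f\,\Gamma\nu$ is bilinear, and it is continuous in $\nu$ on the compact convex set of probability measures on $K$. By the minimax theorem there is one such $\nu$ for which $\int f\,\Gamma\nu\le C\alpha^{-1/q'}$ for all the above $f$. Thus $\int_{4Q}(\Gamma\nu)^q\le C\alpha^{1-q}$, and we take $\mu=\alpha\nu$. Outside $4Q$ the potential is bounded, by \eqref{size}.
\end{proof}

\section{The Kolmogorov model}\label{S:model}

This section motivates the construction which follows. By \eqref{Ym},
\begin{equation}\label{uncorr}
\cL e^{\kappa m}=\kappa\bigl((1-\kappa)|\xi_0|^2-\Delta_0m\bigr)e^{\kappa m},
\end{equation}
and $\Delta_0m$ is a constant multiple of $1/s$. For the heat operator $\varrho^{-2}\asymp s^{-1}+|\xi_0|^2$. Hence, for $\beta>0$ and small $\kappa$, the function $b=s^{-\beta}e^{\kappa m}$ satisfies $\cL b\geq c\varrho^{-2}b$.

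For $\cL=\p_t-\p_{xx}-x\p_y$ we have instead
\[
m=\frac{x^2}s-\frac{3xy}{s^2}+\frac{3y^2}{s^3},\qquad\xi_0=\frac{2x}s-\frac{3y}{s^2},\qquad\xi_1=\frac{6y}{s^3}-\frac{3x}{s^2}.
\]
On the line $2sx=3y$ the good term in \eqref{uncorr} vanishes, as observed in \cite[Section 3]{G}. On the same line
\[
\varrho^{-2}\asymp s^{-1}\bigl(1+(x^2/s)^{1/3}\bigr),
\]
so a gain of order $1/s$ is not enough.

Put $\eta_0=s^{1/2}\xi_0$ and $\eta_1=s^{3/2}\xi_1$. If $\eta_0$ has weight $1$ and $\eta_1$ has weight $3$, the leading part of $sY$ is $\eta_1\p_{\eta_0}$, which raises homogeneity by two. A function of degree zero for these weights is bounded, and yet its derivative along $\eta_1\p_{\eta_0}$ has the required size. To obtain the required sign, let $\la_\pm$ be the positive solutions of
\[
\int_0^\infty e^{-\la\tau}(\eta_0\pm\tau\eta_1)^2d\tau=1,\qquad\text{that is,}\qquad\la^3=\eta_0^2\la^2\pm2\eta_0\eta_1\la+2\eta_1^2 .
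\]
Implicit differentiation gives
\[
\eta_1\p_{\eta_0}\log\frac{\la_+}{\la_-}=\frac23\,(2\eta_1^2)^{1/3}\qquad\text{on }\{\eta_0=0,\ \eta_1\neq0\}.
\]
This is the missing term.

\section{The corrected barriers}\label{S:bar}

\subsection{Similarity variables}

We use the variable
\[
\eta=D_{\sqrt s}\,\xi=\tfrac12S^{-1}D_{1/\sqrt s}\,x .
\]
Then $m=P(\eta):=\langle S\eta,\eta\rangle$. On functions of $\eta$, the operators $sY$ and $\sqrt s\,\nabla_0$ act as
\[
X=\langle M\eta,\nabla_\eta\rangle,\quad M=S^{-1}(\tfrac12E-B)S,\qquad\text{and}\qquad Z=\tfrac12(S^{-1}\nabla_\eta)_0 .
\]
The eigenvalues of $M$ are the positive numbers $j+\frac12$. At $s=1$, the identities \eqref{S} give $(\frac12E-B)S+S(\frac12E-B)^T=\Pi$. Therefore
\begin{equation}\label{M}
M=B^T+S^{-1}\Pi-\tfrac12E,\qquad XP=|\eta_0|^2,\qquad ZP=\eta_0 .
\end{equation}
Introduce the linear vector fields
\[
X_+=X,\qquad X_-=-X+2\eta_0\cdot Z .
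\]
Both satisfy $X_\pm P=|\eta_0|^2$. Since $\cL^*h=0$ and $\nabla_0h=-h\xi_0$ in $\{t<0\}$, every smooth $g=g(\eta)$ satisfies
\begin{equation}\label{sim}
s\cL g=X_+g-Z\cdot Zg,\qquad sh^{-1}\cL^*(hg)=X_-g-Z\cdot Zg .
\end{equation}

\subsection{Construction of the bounded correction}

For $\la>0$, let
\[
H_\pm(\la,\eta)=\int_0^\infty e^{-\la\tau}\,|\Pi e^{\pm\tau B^T}\eta|^2\,d\tau .
\]
The coefficients of the polynomial $\tau\mapsto\Pi e^{\tau B^T}\eta$ are $B_1^T\cdots B_j^T\eta_j/j!$. Since each $B_j^T$ is injective, this polynomial is nonzero when $\eta\neq0$. In that case $H_\pm$ decreases from $\infty$ to $0$ in $\la$, with $\p_\la H_\pm<0$. Hence the equations $H_\pm(\la_\pm(\eta),\eta)=1$ define smooth positive functions $\la_\pm$ on $\R^n\setminus\{0\}$. A change of variable gives $H_\pm(\la,D_a\eta)=H_\pm(\la/a^2,\eta)$, and so
\[
\la_\pm(D_a\eta)=a^2\la_\pm(\eta).
\]

Fix a smooth function $\psi$ with $0\le\psi\le1$, $\psi=0$ for $|\eta|\le1$ and $\psi=1$ for $|\eta|\geq2$. Put
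\[
\Lambda=1-\psi+\psi\la_+,\qquad\ell=\min\{1,|\eta|^2\}.
\]
By homogeneity and \eqref{rho},
\begin{equation}\label{Lam}
1+\ell\Lambda\asymp\Lambda\asymp1+\sum_j|\eta_j|^{2/(2j+1)}\asymp s\varrho^{-2}.
\end{equation}

The derivatives of $\log\la_\pm$ with respect to $\eta_j$ are $D_a$-homogeneous of degree $-(2j+1)$. Thus, for $|\eta|\geq1$, we have $|\nabla\log\la_\pm|\le C\Lambda^{-1/2}$, and the second derivatives of $\log\la_\pm$ are bounded. Also $|\eta_0|\le C\Lambda^{1/2}$, and $\langle E\eta,\nabla\log\la_\pm\rangle=2$ by Euler's identity. With $X_0=\langle B^T\eta,\nabla_\eta\rangle$, it follows from \eqref{M} that
\begin{equation}\label{XX0}
|(X-X_0)\log\la_\pm|\le C\qquad\text{for }|\eta|\geq1 .
\end{equation}
Since $X_0\log\la_+$ is homogeneous of degree two, and $\Lambda=1$ for $|\eta|\le1$, we also have
\begin{equation}\label{XLam}
|X\log\Lambda|\le C\ell\Lambda\qquad\text{in }\R^n .
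\end{equation}

\begin{lemma}[The correction]\label{L:corr}
There is $G\in C^\infty(\R^n)$, bounded together with its first and second derivatives, such that
\[
X_+(P+G)\geq c\,\ell\Lambda,\qquad X_-(P-G)\geq c\,\ell\Lambda .
\]
\end{lemma}

\begin{proof}
The positive definite form $H(\eta)=\int_0^\infty|e^{-\tau M}\eta|^2d\tau$ satisfies $XH=|\eta|^2$. Define
\[
G_1=\log\frac{1+H}{1+P},\qquad G_2=\psi\log\frac{\la_+}{\la_-}.
\]
The function $G_1$ is a version of the correction in \cite{G}, made smooth at the origin. Both functions are bounded, they have bounded second derivatives, and $|\nabla G_1|^2+|\nabla G_2|^2\le C\ell$. By \eqref{M},
\begin{equation}\label{G1}
XG_1=\frac{|\eta|^2}{1+H}-\frac{|\eta_0|^2}{1+P}\geq c\,\ell-|\eta_0|^2 .
\end{equation}

An integration by parts in $\tau$ gives $X_0H_\pm=\pm(\la H_\pm-|\eta_0|^2)$, with $\la$ held fixed. Differentiating the equations which define $\la_\pm$, we obtain
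\[
X_0\log\frac{\la_+}{\la_-}=\sum_\pm\frac{1-|\eta_0|^2/\la_\pm}{|\p_\la H_\pm(\la_\pm,\eta)|}.
\]
The functions $\la_\pm$ and $|\p_\la H_\pm(\la_\pm,\eta)|^{-1}$ are positive, continuous and homogeneous of degree two. Hence for $|\eta|\geq2$ the right-hand side is at least $c\Lambda-C|\eta_0|^2$. We combine this with \eqref{XX0}, and recall that $G_2$ is smooth and vanishes for $|\eta|\le1$. The result is
\begin{equation}\label{G2}
XG_2\geq c\,\ell\Lambda-C|\eta_0|^2-C\ell\qquad\text{in }\R^n .
\end{equation}

By \eqref{G1} and \eqref{G2}, for a large constant $A$ the function $G_3=AG_1+G_2$ satisfies $XG_3\geq c\,\ell\Lambda-C|\eta_0|^2$. Moreover $|ZG_3|^2\le C\ell\Lambda$. Let $G=\sigma G_3$ with $\sigma>0$. For both choices of sign,
\begin{align*}
X_\pm(P\pm G)&\geq|\eta_0|^2+\sigma XG_3-2\sigma|\eta_0||ZG_3|\\
&\geq(\tfrac12-C\sigma)|\eta_0|^2+(c\sigma-C\sigma^2)\ell\Lambda .
\end{align*}
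It remains to take $\sigma$ small.
\end{proof}

\subsection{The differential inequalities}

\begin{proof}[Proof of Theorem \ref{T:barrier}]
By Lemma \ref{L:corr} and \eqref{XLam}, we can fix $A$ so large that
\[
f_+=A(P+G)+\log\Lambda,\qquad f_-=A(P-G)
\]
satisfy $X_\pm f_\pm\geq\ell\Lambda$. Since $ZP=\eta_0$, and $G$ and $\log\Lambda$ have bounded first and second derivatives,
\begin{equation}\label{diff}
|Z\cdot Zf_\pm|+|Zf_\pm|^2\le C(1+|\eta_0|^2)\le C(1+\ell\Lambda).
\end{equation}
For $0<\e<1$, consider the barriers
\[
\widetilde\Phi=s^{-\gamma/2}\exp\bigl(\gamma f_+(\e\eta)\bigr),\qquad
\widetilde\Psi=h\,s^{1/2}\exp\bigl(f_-(\e\eta)\bigr).
\]
The linear fields $X_\pm$ commute with the substitution $\eta\mapsto\e\eta$, while each $Z$ produces a factor $\e$. Thus \eqref{sim} and $Ys=-1$ give
\begin{align*}
s\cL\widetilde\Phi/\widetilde\Phi&=\tfrac\gamma2+\gamma X_+f_+-\e^2\bigl(\gamma Z\cdot Zf_++\gamma^2|Zf_+|^2\bigr),\\
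s\cL^*\widetilde\Psi/\widetilde\Psi&=\tfrac12+X_-f_--\e^2\bigl(Z\cdot Zf_-+|Zf_-|^2\bigr),
\end{align*}
where the right-hand sides are evaluated at $\e\eta$. By \eqref{diff} we can fix $\e$ so small that both are at least $c(1+\ell\Lambda)(\e\eta)$. For this $\e$ we have $\Lambda(\e\eta)\asymp\Lambda(\eta)$, and \eqref{Lam} yields
\[
\cL\widetilde\Phi\geq c\varrho^{-2}\widetilde\Phi,\qquad\cL^*\widetilde\Psi\geq c\varrho^{-2}\widetilde\Psi\qquad\text{in }\{t<0\}.
\]
Put $\kappa=A\e^2$. Because $G$ is bounded, $\widetilde\Phi\asymp\Phi$ and $\widetilde\Psi\asymp\Psi$.

Let $g\in C_c^\infty(\{t<0\})$ satisfy $0\le g\le\cL\widetilde\Phi$. The potential $\Gamma g$ vanishes at early times and tends to zero at infinity. Since $\widetilde\Phi>0$, the maximum principle in time strips gives $\Gamma g\le\widetilde\Phi$. Letting $g$ increase to $\cL\widetilde\Phi$, we obtain the first inequality in \eqref{schur}. The second follows in the same way with time reversed, since $\Gamma^*g$ vanishes for $t$ close to $0$.
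\end{proof}

\section{Potential-theoretic estimates}\label{S:pot}

In this section the pole is the origin, which may or may not belong to $F$.

\subsection{The contribution of one Whitney ball}

Fix a smooth nonincreasing function $\vartheta$ with $\vartheta=1$ on $(-\infty,-2]$ and $\vartheta=0$ on $[-1,\infty)$. For $\tau>0$ put $\vartheta_\tau(t)=\vartheta(t/\tau)$ and
\[
d\pi_\tau=|\vartheta_\tau'(t)|\,h(x,t)\,dx\,dt .
\]
This is a probability measure on $\{\tau\le s\le2\tau\}$, and it is the image of $\pi_1$ under $\delta_{\sqrt\tau}$.

\begin{lemma}\label{L:one}
Let $\varphi$ be admissible for $\capa(K_i,2Q_i)$. Then, for every $\tau>0$,
\begin{equation}\label{one}
\int_{\{\varphi\le1/4\}}U_{K_i}\,d\pi_\tau\le Ch_i\cE(\varphi),\qquad
\pi_\tau(\{\varphi>\tfrac14\})\le C\tau^\gamma h_i\cE(\varphi).
\end{equation}
Moreover, $U_{K_i}(0)\le Ch_ic_i$.
\end{lemma}

\begin{proof}
Let $T:\R\to[0,1]$ be smooth, with $T=1$ on $(-\infty,\frac14]$ and $T=0$ on $[\frac12,\infty)$. Put $\chi=T(\varphi)^{2q'}$. The first two derivatives of $T^{2q'}$ are bounded by $CT^{2q'-2}=CT^{2q'/q}$ and are supported in $[\frac14,\frac12]$. In $\{t<0\}$ we have $\cL^*(h\chi)=h(\cL^*\chi+2\xi_0\cdot\nabla_0\chi)$, and $|\xi_0|\le C/r_i$ on $2Q_i$. Therefore
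\[
|\cL^*(h\chi)|\le Ch\chi^{1/q}J,\qquad J=|Y\varphi|+|\nabla_0^2\varphi|+\frac{|\nabla_0\varphi|^2}\varphi+\frac{|\nabla_0\varphi|}{r_i}.
\]

Let $u=u_f$, where $0\le f\in C_c^\infty(\{\varphi>\frac12\})$. We test its equation with $\vartheta_\tau h\chi$. This is legitimate because $u$ is bounded and vanishes at early times, while the test function has Gaussian decay in $x$. Since $f\chi=0$, Young's inequality gives
\begin{align*}
\int\chi u\,d\pi_\tau+\int\vartheta_\tau h\chi u^q&=-\int\vartheta_\tau u\,\cL^*(h\chi)\\
&\le\int\vartheta_\tau h\chi u^q+C\int_{2Q_i}hJ^{q'}.
\end{align*}
By \eqref{poin}, $\int\chi u\,d\pi_\tau\le Ch_i\cE(\varphi)$. By Lemma \ref{L:max}, $U_{K_i}$ is dominated by an increasing limit of such functions $u$. This proves the first inequality in \eqref{one}.

The function $U_{K_i}$ is continuous at the origin, and $\varphi$ vanishes near the origin. Letting $\tau\to0$ and then minimizing over $\varphi$, we obtain $U_{K_i}(0)\le Ch_ic_i$.

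Finally, \eqref{poin} gives $|\{\varphi>\frac14\}|\le Cr_i^{2q'}\cE(\varphi)$, and the density of $\pi_\tau$ on $2Q_i$ is at most $Ch_i/\tau$. If $2Q_i$ meets the support of $\pi_\tau$, then $r_i^2\le C\tau$, since $\varrho^2\le s$. As $q'-1=\gamma$, the second inequality in \eqref{one} follows.
\end{proof}

\subsection{The interaction estimate}

Let $\mu_i\in\cM(K_i)$ be the measure given by Lemma \ref{L:meas} for the ball $Q_i$.

\begin{lemma}\label{L:inter}
Let $I$ be a finite set of indices, and let $\mu=\sum_{i\in I}\mu_i$. Then
\begin{equation}\label{inter}
\int h\,(\Gamma\mu)^q\,dz\le C\sum_{i\in I}h_ic_i .
\end{equation}
Consequently there is $\la>0$, independent of $F$ and $I$, such that
\begin{equation}\label{lower}
u_{\la\mu}(0)\geq c\sum_{i\in I}h_ic_i .
\end{equation}
\end{lemma}

\begin{proof}
All sums run over $I$. Write $\Gamma\mu_i=1_{4Q_i}\Gamma\mu_i+g_i$. The bounded overlap of the balls $4Q_i$ and Lemma \ref{L:meas} give
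\[
\int h\Bigl(\sum_i1_{4Q_i}\Gamma\mu_i\Bigr)^q\le C\sum_ih_i\int_{4Q_i}(\Gamma\mu_i)^q\le C\sum_ih_ic_i .
\]

If $z\notin4Q_i$, then $\Gamma(z;\cdot)$ is annihilated by $\cL^*$ in $2Q_i$. By hypoellipticity and invariance, its maximum on $\overline{Q_i}$ is at most $C$ times its average on $2Q_i$. The mass of $\mu_i$ is at most $Cr_i^{-2-2\gamma}|Q_i|$, by \eqref{capsize}. Hence, with $\omega_i=\omega(z_i)$,
\[
\omega_i^\gamma g_i(z)\le C\omega_i^\gamma r_i^{-2-2\gamma}\int_{2Q_i}\Gamma(z;\zeta)\,d\zeta\le C\int_{2Q_i}\Gamma(z;\zeta)\,(\varrho^{-2}\Phi)(\zeta)\,d\zeta .
\]
Summing over $i$ and using the first inequality in \eqref{schur}, we find $\sum_i\omega_i^\gamma g_i\le C\Phi$ in $\{t<0\}$. Since $\Phi^{q-1}=\varrho^{-2}\omega$, H\"older's inequality gives
\[
\Bigl(\sum_ig_i\Bigr)^q\le\Bigl(\sum_i\omega_i^\gamma g_i\Bigr)^{q-1}\sum_i\frac{g_i}{\omega_i}\le C\varrho^{-2}\omega\sum_i\frac{\Gamma\mu_i}{\omega_i}.
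\]
We multiply by $h$ and integrate. By Tonelli's theorem and the second inequality in \eqref{schur},
\[
\int h\Bigl(\sum_ig_i\Bigr)^q\le C\sum_i\frac1{\omega_i}\int\Gamma^*(\varrho^{-2}\Psi)\,d\mu_i\le C\sum_i\frac1{\omega_i}\int h\omega\,d\mu_i\le C\sum_ih_ic_i .
\]
This proves \eqref{inter}.

The origin does not belong to $\supp\mu$, and $\Gamma\mu(0)=\int h\,d\mu\geq c\sum_ih_ic_i$. Thus \eqref{umu} and \eqref{inter} give
\[
u_{\la\mu}(0)\geq\la\Gamma\mu(0)-\la^q\int h(\Gamma\mu)^q\geq(c\la-C\la^q)\sum_ih_ic_i,
\]
and \eqref{lower} follows for small $\la$.
\end{proof}

\section{Proof of Theorems \ref{T:wiener} and \ref{T:two}}\label{S:proof}

\begin{proof}[Proof of Theorem \ref{T:wiener}]
By left invariance we may take $z_*=0$.

\smallskip\noindent
\emph{Convergence implies irregularity.}
Suppose that $\cW_F(0)<\infty$. Choose admissible functions $\varphi_i$ for $\capa(K_i,2Q_i)$ such that $W=\sum_ih_i\cE(\varphi_i)<\infty$. Fix $R$ with $\pi_1(Q(0,R))\geq\frac12$, and let
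\[
A_\tau=\bigl\{z\in Q(0,R\sqrt\tau)\cap\{t<0\}:\ \varphi_i(z)\le\tfrac14\text{ for all }i\bigr\}.
\]
Every point of $F\cap\{t<0\}$ lies in some $K_i$, where $\varphi_i\geq1$. Hence $A_\tau\subset\Omega$. By \eqref{one} and \eqref{subadd},
\[
\pi_\tau(A_\tau)\geq\tfrac12-C\tau^\gamma W,\qquad\int_{A_\tau}U_F\,d\pi_\tau\le CW .
\]
For all small $\tau$, therefore, $A_\tau$ contains a point at which $U_F\le4CW$. As $\tau\to0$ these points tend to the origin from earlier times. In particular, the origin is not $q$-regular.

\smallskip\noindent
\emph{Divergence implies regularity.}
Let $I$ be finite, and let $u_{\la\mu}$ be as in Lemma \ref{L:inter}. It is a solution in $\Omega$, so $u_{\la\mu}\le U_F$ there. It is also continuous at the origin. By \eqref{lower},
\[
\liminf_{\Omega\ni z\to0}U_F(z)\geq u_{\la\mu}(0)\geq c\sum_{i\in I}h_ic_i .
\]
If $\cW_F(0)=\infty$, the right-hand side can be made arbitrarily large.
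\end{proof}

\begin{proof}[Proof of Theorem \ref{T:two}]
Let $V=\sup\{u_\mu:\mu\in\cM(F)\}$ in $\Omega=\R^{n+1}\setminus F$. This family is directed upward, so $V$ is a solution by Lemma \ref{L:comp}. If $0\in\Omega$, then \eqref{lower}, \eqref{subadd} and Lemma \ref{L:one} give
\[
c\,\cW_F(0)\le V(0)\le U_F(0)\le\sum_iU_{K_i}(0)\le C\,\cW_F(0).
\]
By left invariance this proves \eqref{two}. It also shows that $V\geq2\e U$ in $\Omega$, where $U=U_F$ and $\e\in(0,\frac12)$ is a constant.

It remains to prove that $V=U$. By subadditivity and \eqref{KO}, $U_F$ is the limit of $U_{F\cap\overline{Q(0,R)}}$ as $R\to\infty$. We may therefore assume that $F$ is compact. Following a device of Marcus and V\'eron \cite{MV98}, put
\[
w=V-\e(U-V)\geq\e U .
\]
Since $(1+\e)V=w+\e U$, convexity gives $(1+\e)V^q\le w^q+\e U^q$. This means that $\cL w+w^q\geq0$ in $\Omega$. We claim that $u_\mu\le w$ for every $\mu\in\cM(F)$. The claim gives $V\le w$, and hence $V=U$.

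Write $v=u_\mu$ and $O_\delta=\{d(\cdot,F)>\delta/2\}$. As in the proof of Lemma \ref{L:max}, choose $0\le f\in C_c^\infty(F_\delta)$ with $\e u_f\geq U$ on the compact set $\p O_\delta$. By Lemma \ref{L:comp}, $U\le u_f\le U^\delta$ in $O_\delta$. Consider there
\[
g=v-w-\e(u_f-U),\qquad\text{so that}\qquad g\le v-w,\quad g\le v-\e u_f .
\]
Since $v\le U$, we have $g\le0$ on $\p O_\delta$. Also $g\le\Gamma\mu$, which tends to zero at infinity. On $\{g>0\}$ we have $w<v$ and $u_f<v/\e$, and so
\[
\cL g\le w^q-v^q+\e(u_f^q-U^q)\le e_\delta:=\min\bigl\{(v/\e)^q,\ (U^\delta)^q-U^q\bigr\}.
\]
The function $e_\delta$ is bounded on $O_\delta$ and vanishes at early times. The maximum principle gives $g\le\Gamma(e_\delta1_{O_\delta})$. Thus, for fixed $z\in\Omega$ and small $\delta$,
\[
v(z)-w(z)\le\e(U^\delta-U)(z)+\Gamma(e_\delta1_\Omega)(z).
\]
As $\delta\to0$, both $U^\delta-U$ and $e_\delta$ tend to zero at each point of $\Omega$. By \eqref{umu}, $\Gamma(v^q)(z)\le\Gamma\mu(z)<\infty$. Dominated convergence now gives $v(z)\le w(z)$, as claimed.
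\end{proof}

\begin{proof}[Proof of Corollary \ref{C:pet}]
Let $F^*$ be the union of those balls $Q_i$ whose closure meets $F$. By \eqref{capsize} and Lemma \ref{L:whitney},
\[
c\int_{F\cap\{t<0\}}h\varrho^{-2q'}\le\cW_F(0)\le C\int_{F^*}h\varrho^{-2q'}.
\]
By \eqref{Lam}, $c(1+|\eta_0|^2)\le s\varrho^{-2}\le C(1+|\eta|^2)$. Hence, for $a\geq0$, polar coordinates in the variable $S^{1/2}\eta$ give
\[
\int_{\{m(\cdot,-s)\geq a\}}h\varrho^{-2q'}dx\asymp s^{-q'}\int_{\{P\geq a\}}\Lambda^{q'}e^{-P}d\eta\asymp s^{-1-\gamma}(1+a)^{\frac n2+\gamma}e^{-a}.
\]
In particular, the times $s\geq\frac12$ contribute a finite amount to both bounds. For $s<\frac12$ the section of $F$ is $\{m\geq L(s)\}$. By Lemma \ref{L:whitney} and the monotonicity of $L$, the section of $F^*$ is contained in $\{m\geq L(2s)-1\}$. Thus $\cW_F(0)$ is infinite exactly when the integral in the statement is, and Theorem \ref{T:wiener} applies.
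\end{proof}

\begin{remark}\label{R:rings}
The literal analogue of the Evans--Gariepy series does not characterize $q$-regularity. Consider the heat operator with $\gamma<n/2$, and for small $s$ let
\[
L(s)=\gamma\log\tfrac1s+(1+\tfrac n2)\log\log\tfrac1s .
\]
By Corollary \ref{C:pet} the origin is $q$-regular. For large $j$, let $A_j$ be the closure of $F\cap\{2^j\le h\le2^{j+1}\}$, and let $s_j$ be the small solution of $c_*s_j^{-n/2}e^{-L(s_j)}=2^j$. Then $\log(1/s_j)\asymp j$. On $A_j\setminus\{0\}$ we have $s\le s_j$ and $m\le L(s_j)+\frac n2\log(s_j/s)$, so that $|x|^2\le Cjs_j$. By \eqref{capsize},
\[
2^j\capa(A_j,\R^{n+1})\le C2^j(js_j)^{\frac n2-\gamma}\le Cj^{-1-\gamma},
\]
and these terms have a finite sum.
\end{remark}

\end{document}
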